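\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=32mm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\fmod}{mod}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\cStab}{\mathrm{Stab}^{\circ}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
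\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1}:}

\begin{document}

\title{Stability Manifolds of Crepant Resolutions Need Not Be Aspherical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to\Spec R$ be a crepant resolution of a complete local Gorenstein $3$-fold singularity, and let $\cD$ be the category of complexes supported on the closed fibre. We show that the principal component $\cStab\cD$ of the stability manifold need not be contractible, and that neither need its universal cover. This happens for infinitely many abelian quotient singularities $\bC^3/G$, the first with $|G|=12$, and for infinitely many isolated singularities, each the quotient of the base of a smooth $3$-fold flop by a group of order three. In every case some higher homotopy group of $\cStab\cD$ is infinitely generated. So the $K(\pi,1)$ picture suggested by Kleinian singularities and by flops does not extend to the three-dimensional McKay correspondence. The proof lifts spherical twists to the universal cover, builds from them a chiral element that commutes with a $3$-group of symmetries, and applies Smith theory.
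\end{abstract}
\maketitle

\section{Introduction}

Let $(R,\m)$ be a complete local Gorenstein $\bC$-algebra of dimension three with a noncommutative crepant resolution (NCCR) $\Lambda$, and let $f\colon X\to\Spec R$ be a projective crepant resolution. By \cite{BKR,VdB,B1} there is an $R$-linear derived equivalence between $X$ and $\Lambda$, and it identifies
\[
\cD:=\{a\in\Db(\coh X)\mid \Supp a\subseteq f^{-1}(\m)\}
\]
with the category of complexes of $\Lambda$-modules with finite length cohomology. The finite length modules form a heart $\cB$, which singles out a connected component $\cStab\cD$ of the space of Bridgeland stability conditions. This paper is about the homotopy type of that component.

\subsection{The $K(\pi,1)$ Expectation}
Bridgeland asked whether stability manifolds are always contractible \cite[3.4]{B3}, and crepant resolutions supply much of the evidence. For a Kleinian singularity, the principal component covers the complement of an affine root arrangement \cite{B4}, and so is aspherical by \cite{PS}. For a $3$-fold flop, Hirano and Wemyss \cite{HW} prove that the principal component for the null category is the universal cover of the complement of a simplicial arrangement, and hence contractible by Deligne \cite{D}. They also show that normalised stability conditions on $\cD$ cover the complement of an affine version of that arrangement. Components of finite type are always contractible \cite{QW}, and contractibility for K3 surfaces has recently been announced \cite{FLL}.

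Much less is known once $f$ contracts a divisor to a point. The component for local $\bP^2$ is simply connected \cite{BM}, certain loci of invariant stability conditions are understood \cite{BDG}, and NCCRs of isolated singularities are studied in \cite{HH}.

In other settings Bridgeland's question now has a negative answer. Smooth projective varieties can have disconnected stability manifolds \cite{N,OY}, and components with higher homotopy have been constructed from flat surfaces \cite{CHQY1} and from projective varieties \cite{HR}. To our knowledge the problem has remained open for crepant resolutions of $3$-fold singularities. Here $\Lambda$ is a noetherian Calabi--Yau algebra, the heart has finite length, and central charges are defined on the whole Grothendieck group.

\subsection{Main Results}
We show that the expectation fails here too, already for the McKay quiver of an abelian group. Write $V\subset\mathrm{SL}_3(\bC)$ for the Klein four-group of diagonal sign matrices, and $\mu_3$ for the scalar matrices.

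\begin{thm}[\ref{quotient cor}, \ref{isolated cor}]\label{main intro}
Suppose that $R$ is one of the following.
\begin{enumerate}
\item $\bC[[x_1,x_2,x_3]]^G$, where $G=V\times A$, and $A\subset \mathrm{SL}_3(\bC)$ is a finite $3$-group of diagonal matrices that contains $\mu_3$ and is normalised by the permutation matrices.
\item The isolated singularity $\widetilde R_m^{\,\mu_3}$, where $m\geq1$,
\[
\widetilde R_m:=\frac{\bC[[W,X_1,X_2,X_3]]}{(W^2-X_1X_2X_3-X_1^{6m}-X_2^{6m}-X_3^{6m})},
\]
and $\mu_3$ fixes $W$ and scales the $X_i$ simultaneously.
\end{enumerate}
Then $R$ has an NCCR for which both $\cStab\cD$ and its universal cover have infinite dimensional homology with $\bF_3$-coefficients. In particular $\cStab\cD$ is not contractible, and $\pi_k(\cStab\cD)$ is infinitely generated for some $k\geq2$.
\end{thm}

In (1) the NCCR is the skew group algebra. The case $A=\mu_3$ gives $G\cong\bZ_2\times\bZ_6$, and $X$ resolves the quotient of local $\bP^2$ by $V$. Larger choices of $A$ give, for instance, the toric singularities $xyz=w^n$ with $n=6,18,54,\dots$. In (2) the ring $\widetilde R_m$ is the base of a smooth $cD_4$ flop, so these examples differ from the setting of \cite{HW} only by a group of order three.

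Since the obstruction persists on the universal cover, it is not caused by an unfaithful group action. It rules out every description of the kind recalled above in which the base is a $K(\pi,1)$.

\begin{cor}[\ref{no cover}]
For $R$ as in Theorem~\ref{main intro}, neither $\cStab\cD$ nor $\cStab\cD/\bC$ is a covering space of an aspherical space or orbifold.
\end{cor}

The argument does not determine the degree $k$, nor whether $\cStab\cD$ is simply connected. It also depends on symmetry, so it does not decide how common the failure is.

\subsection{Chiral Twists}
No description of $\cStab\cD$ is available in these examples, and the proof does not need one. Take $G=V\times\mu_3$. The group $\mathfrak S_3$ permutes the coordinates; let $g$ be a $3$-cycle and $s$ a transposition. Every $g$-invariant central charge turns out to be $s$-invariant. Hence $s$ fixes pointwise the component of the $g$-fixed locus through the most symmetric stability condition.

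On the other hand, $\cB$ contains three mutually orthogonal spherical objects that form a $g$-orbit, and this orbit is \emph{chiral}: it is not preserved by $s$. The product of the three twists commutes with $g$, and its powers produce infinitely many components of the $g$-fixed locus. By Smith theory this cannot happen in a contractible manifold. Geometrically, the three objects are curves whose simultaneous flop is not projective; see Remark~\ref{geometry}.

Two ingredients have close precedents. Nordskova \cite{N} observed that an autoequivalence which is trivial on K-theory and has a fixed point fixes a whole component. We apply this to a fixed locus inside a single component. Smith theory is used by Chen, Huang, Qiu and Yu \cite{CHQY2} to prove that certain strata of abelian differentials are not aspherical.

To run the argument on the universal cover, we must lift twists and control the relations between the lifts. The following holds in any $3$-Calabi--Yau category with an algebraic heart.

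\begin{thm}[\ref{relations}]
The twist $T_S$ in each spherical simple $S$ has a preferred lift $t_S$ to the universal cover of the stability component. Lifts of twists in orthogonal simples commute. Furthermore, $t_S$ commutes with $t_Et_Ft_E^{-1}$ whenever $E,F,S$ are distinct spherical simples such that $\Ext^1(F,E)=0=\Ext^1(E,S)$ and $T_EF$ is orthogonal to $S$.
\end{thm}

Relations of this shape are familiar from braid groups of quivers with potential \cite{GM,Q} and from cluster exchange groupoids \cite{KQ2}. We give a direct proof, using only the rotation of phases.

\section{Tilting via Rotation}\label{sec tilt}

In this section we attach to each tilt between algebraic hearts a preferred way of moving in the universal cover of the stability manifold. Throughout Sections~\ref{sec tilt}--\ref{sec smith}, $\cD$ is any $\bC$-linear $3$-Calabi--Yau triangulated category with a dg enhancement, in which all spaces $\Hom^*(E,F)$ are finite dimensional. We call $E$ and $F$ \emph{orthogonal} if $\Hom^*(E,F)=0$. By duality this condition is symmetric.

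\subsection{Hearts and Tilts}
The heart of a bounded t-structure is \emph{algebraic} if it has finite length and finitely many simples. The simples then form a basis of $K_0(\cD)$. We assume that such a heart exists.

Given a torsion pair $(\cT,\cF)$ in a heart $\cH$, write $\cH_\cT$ for the tilted heart, which is the extension closure of $\cF$ and $\cT[-1]$. Write $\cH\succeq\cH'$ if $\cH'=\cH_\cT$ for some $\cT$. As is standard, this is equivalent to the inclusions of aisles
\[
\cD^{\leq0}_{\cH}\subseteq\cD^{\leq0}_{\cH'}\subseteq\cD^{\leq1}_{\cH}.
\]
It follows that
\begin{equation}\label{order}
\cH\succeq\cH'\iff\cH'[1]\succeq\cH,
\qquad\text{and}\qquad
\cT\subseteq\cT'\implies\cH_\cT\succeq\cH_{\cT'}.
\end{equation}

Let $S$ be a simple object of an algebraic heart $\cH$ with $\Ext^1(S,S)=0$. The \emph{simple tilts} at $S$ are
\[
\rL_S\cH:=\cH_{\langle S\rangle}\qquad\text{and}\qquad \rR_S\cH:=\cH_{{}^\perp S}[1],
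\]
where ${}^\perp S=\{E\in\cH\mid\Hom(E,S)=0\}$. When $S$ is spherical, the twist $T_S$ of \cite{ST} is the autoequivalence defined by the triangles
\[
\Hom^*(S,E)\otimes S\to E\to T_SE\to .
\]
It satisfies $T_SS\cong S[-2]$, it fixes all objects orthogonal to $S$, and $\Phi T_S\Phi^{-1}$ agrees on objects with $T_{\Phi S}$ for every autoequivalence $\Phi$. The following is known; see \cite[5.4]{KQ1} and \cite[\S7]{BS}.

\begin{lem}\label{simple tilts}
With notation as above, the following statements hold.
\begin{enumerate}
\item $\rL_S\cH$ is algebraic. Its simples are $S[-1]$ and, for each simple $E\neq S$ of $\cH$, the middle term of the universal extension $0\to E\to E'\to \Ext^1(S,E)\otimes S\to0$.
\item $\rR_S\cH$ is algebraic. Its simples are $S[1]$ and, for each simple $E\neq S$ of $\cH$, the middle term of the universal extension $0\to\Ext^1(E,S)^*\otimes S\to E''\to E\to 0$.
\item $\rL_{S[1]}\rR_S\cH=\cH=\rR_{S[-1]}\rL_S\cH$.
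\item If $S$ is spherical, then $T_S(\rR_S\cH)=\rL_S\cH$, and hence $T_S\cH=\rL_{S[-1]}\rL_S\cH$.
\end{enumerate}
\end{lem}

\subsection{Chambers and Rotation}
Write $\Stab\cD$ for the space of stability conditions with the support property with respect to $K_0(\cD)$. It is a complex manifold, and taking central charges is a local isomorphism to $\Hom(K_0(\cD),\bC)$ \cite{B2}. Each algebraic heart has an open \emph{chamber}
\[
U_\cH:=\{(Z,\cH)\mid \im Z(S)>0\text{ for all simples }S\in\cH\},
\]
which the central charge identifies with a product of upper half planes.

The group $\bR$ acts on $\Stab\cD$ by rotation. If $\sigma$ has central charge $Z$ and slicing $\cP$, then $\rho_a\sigma$ has central charge $e^{\ii\pi a}Z$ and heart $\cP(-a,1-a]$. In particular $\rho_1U_\cH=U_{\cH[-1]}$.

\begin{lem}\label{rotation}
Suppose that $\cH\succeq\cH'$ are algebraic, $\sigma=(Z,\cH)\in U_\cH$, and $0<a<1$. Then $\rho_a\sigma\in U_{\cH'}$ if and only if $\im(e^{\ii\pi a}Z)$ is positive on the simples of $\cH'$. The set of such pairs $(\sigma,a)$ is non-empty and connected.
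\end{lem}
\begin{proof}
The condition is clearly necessary. Suppose that it holds, and let $(\cT,\cF)$ be the torsion pair defining $\cH'$. Non-zero objects of $\cF$ lie in both hearts, so have phase less than $1-a$. Since $\cF$ is closed under subobjects, $\cF\subseteq\cP(0,1-a)$. Similarly non-zero objects of $\cT$ have phase greater than $1-a$, and $\cT$ is closed under quotients, so $\cT\subseteq\cP(1-a,1]$. Thus $\cH'\subseteq\cP(-a,1-a]$, and nested hearts of bounded t-structures coincide.

For the last statement, $(\sigma,a)\mapsto(\im Z,\,\im(e^{\ii\pi a}Z),\,a)$ identifies the set of pairs with the product of two open orthants and an interval.
\end{proof}

\subsection{Lifted Chambers}
Fix a component $\Sigma$ of $\Stab\cD$ that contains a chamber, and let $\widetilde\Sigma$ be its universal cover. By Lemma~\ref{rotation}, if $\cH\succeq\cH'$ are algebraic and one of their chambers lies in $\Sigma$, then so does the other. Rotation lifts to an action of $\bR$ on $\widetilde\Sigma$. By uniqueness of path lifting, this action commutes with every lift of every autoequivalence that preserves $\Sigma$.

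\begin{dfn}
A \emph{lifted chamber over $\cH$} is a connected component of the preimage of $U_\cH$ in $\widetilde\Sigma$. If $\sU$ and $\sU'$ are lifted chambers over $\cH\succeq\cH'$, write $\sU\to\sU'$ when $\rho_a\sU$ meets $\sU'$ for some $0<a<1$.
\end{dfn}

By the connectedness in Lemma~\ref{rotation}, for each $\sU$ over $\cH$ there is exactly one $\sU'$ over $\cH'$ with $\sU\to\sU'$. Arrows are preserved by lifts of autoequivalences, and in particular by deck transformations. The latter permute the lifts of any chamber simply transitively, so $\sU'$ also determines $\sU$.

\begin{prop}\label{triangle}
Let $\cH\succeq\cH'\succeq\cH''$ be algebraic hearts with $\cH\succeq\cH''$, and suppose that at least one of the two steps is a simple tilt $\rL_S$. If $\sU\to\sU'\to\sU''$ are lifted chambers over these hearts, then $\sU\to\sU''$.
\end{prop}
\begin{proof}
It suffices to find $\sigma\in U_\cH$ and $0<a<b<1$ with $\rho_a\sigma\in U_{\cH'}$ and $\rho_b\sigma\in U_{\cH''}$. Indeed, the lift $\tilde\sigma\in\sU$ then satisfies $\rho_a\tilde\sigma\in\sU'$, and so $\rho_b\tilde\sigma=\rho_{b-a}\rho_a\tilde\sigma\in\sU''$.

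Suppose first that $\cH''=\rL_S\cH'$. Then $S$ lies in both $\cH'$ and $\cH''[1]$. Objects of these two hearts have $\cH$-cohomology in degrees $\{0,1\}$ and $\{-1,0\}$ respectively, so $S\in\cH$. Choose $\im Z$ to be positive on the simples of $\cH$, and choose $\re Z$ to vanish on $S$ and be positive on the other simples of $\cH'$. By Lemma~\ref{simple tilts}(1), $\re Z$ is also positive on all simples of $\cH''$ except $S[-1]$. Now $\im Z(S)>0$, and
\[
\im\bigl(e^{\ii\pi(\frac12+\varepsilon)}Z\bigr)=\cos(\pi\varepsilon)\re Z-\sin(\pi\varepsilon)\im Z .
\]
This is positive on the simples of $\cH'$ for small $\varepsilon<0$, and on the simples of $\cH''$ for small $\varepsilon>0$. By Lemma~\ref{rotation}, $\sigma=(Z,\cH)$ is as required.

Suppose next that $\cH'=\rL_S\cH$. By \eqref{order}, the previous paragraph applies to the triple $\cH''[1]\succeq\cH\succeq\cH'$. It gives $\tau\in U_{\cH''[1]}$ and $0<a<b<1$ with $\rho_a\tau\in U_\cH$ and $\rho_b\tau\in U_{\cH'}$. Since $\rho_1\tau\in U_{\cH''}$, we may take $\sigma=\rho_a\tau$, with angles $b-a$ and $1-a$.
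\end{proof}

\section{Lifting Spherical Twists}\label{sec lift}

Let $\sU$ be a lifted chamber over $\cH$, and let $S$ be a spherical simple of $\cH$. By Lemma~\ref{simple tilts}(4) we have $\cH\succeq\rL_S\cH\succeq T_S\cH$, so $T_S$ preserves $\Sigma$.

\begin{dfn}
Let $\sU\to\sU_1\to\sU_2$ be the lifted chambers over these three hearts. Write $t(\sU,S)$ for the unique lift of $T_S$ to $\widetilde\Sigma$ that takes $\sU$ to $\sU_2$.
\end{dfn}

If $\phi$ is a lift of an autoequivalence $\Phi$, then since $\phi$ preserves arrows,
\begin{equation}\label{equivariance}
t(\phi\sU,\Phi S)=\phi\; t(\sU,S)\,\phi^{-1}.
\end{equation}
The key point is that the lift is unchanged by a simple tilt in which $S$ remains simple.

\begin{lem}\label{transport}
Let $E\neq S$ be spherical simples of $\cH$ with $\Ext^1(E,S)=0$, so that $S$ is also simple in $\cH':=\rL_E\cH$. If $\sU\to\sU'$ are lifted chambers over $\cH$ and $\cH'$, then $t(\sU,S)=t(\sU',S)$.
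\end{lem}
\begin{proof}
Set $T=T_S$, $t=t(\sU,S)$ and $t'=t(\sU',S)$. By definition there are arrows
\[
\sU\to\sU_1\to t\sU\qquad\text{and}\qquad\sU'\to\sU_1'\to t'\sU',
\]
where $\sU_1$ lies over $\cH_1:=\rL_S\cH$, and $\sU_1'$ lies over $\cH_1':=\rL_S\cH'$.

\step{1} $\sU_1\to\sU_1'$. The aisle of $\cH_1'$ is the extension closure of $\cD_\cH^{\leq0}$, $E[-1]$ and $S[-1]$. Hence $\cH_1'$ is a tilt of $\cH$ at a torsion class containing $S$, and so $\cH_1\succeq\cH_1'$ by \eqref{order}. Let $\sV$ be the lifted chamber over $\cH_1'$ with $\sU_1\to\sV$. Applying Proposition~\ref{triangle} to $\sU\to\sU_1\to\sV$ and to $\sU\to\sU'\to\sU_1'$ gives $\sU\to\sV$ and $\sU\to\sU_1'$. Thus $\sV=\sU_1'$.

\step{2} $\cH_1\succeq T\cH'$. Since $E\in{}^\perp S$, the two parts of \eqref{order} give $\rR_S\cH\succeq\cH'$. Now apply $T$, and use Lemma~\ref{simple tilts}(4).

\step{3} Consider the two sequences
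\[
\sU_1\to t\sU\to t\sU'\qquad\text{and}\qquad \sU_1\to\sU_1'\to t'\sU'.
\]
Both end over $T\cH'$, and in both the second step is a simple tilt. By Step 2 and Proposition~\ref{triangle}, $\sU_1\to t\sU'$ and $\sU_1\to t'\sU'$. Hence $t\sU'=t'\sU'$. Since $t$ and $t'$ both lift $T$, they are equal.
\end{proof}

\begin{thm}\label{relations}
Fix a lifted chamber $\sU$ over $\cH$, and write $t_S:=t(\sU,S)$ for each spherical simple $S\in\cH$.
\begin{enumerate}
\item If $E$ and $S$ are orthogonal spherical simples, then $t_Et_S=t_St_E$.
\item If $E,F,S$ are distinct spherical simples such that $\Ext^1(F,E)=0=\Ext^1(E,S)$ and $T_EF$ is orthogonal to $S$, then $t_S$ commutes with $t_Et_Ft_E^{-1}$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\sU^+\to\sU\to\sU^-\to t_E\sU$ be the lifted chambers over $\rR_E\cH$, $\cH$, $\rL_E\cH$ and $T_E\cH$. By Lemma~\ref{simple tilts}, the three steps are the simple tilts at $E[1]$, $E$ and $E[-1]$.

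(1) By orthogonality, Lemma~\ref{transport} applies to the last two steps, so $t(t_E\sU,S)=t_S$. Since $T_ES\cong S$, the left hand side equals $t_Et_St_E^{-1}$ by \eqref{equivariance}.

(2) Since $\Ext^1(F,E)=0$, the object $F$ is simple in $\rR_E\cH$. Furthermore $\Ext^1(E[1],F)=\Hom(E,F)=0$, so $t(\sU^+,F)=t_F$ by Lemma~\ref{transport}. Both $t_E\sU^+$ and $\sU^-$ lie over $\rL_E\cH$ and have an arrow to $t_E\sU$, so they coincide. Hence $T_EF$ is simple in $\rL_E\cH$, and by \eqref{equivariance}
\[
t(\sU^-,T_EF)=t_Et_Ft_E^{-1}.
\]
Since $\Ext^1(E,S)=0$, Lemma~\ref{transport} also gives $t(\sU^-,S)=t_S$. Now apply (1) to $\sU^-$.
\end{proof}

\section{A Fixed Locus Criterion}\label{sec smith}

We use Smith theory in the following form. For $\bZ/p$ acting simplicially it is \cite[III.4.1]{Br}. The statement below follows by equivariant triangulation \cite{I} and induction on the order of the group. No compactness is required.

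\begin{thm}\label{smith}
If a finite $p$-group $P$ acts smoothly on a manifold $Y$, then
\[
\dim H_*(Y^P;\bF_p)\leq\dim H_*(Y;\bF_p).
\]
\end{thm}

Suppose that a finite group $\Gamma$ acts on $\cD$ by autoequivalences preserving an algebraic heart $\cB$. Let $\Sigma$ be the component containing $U_\cB$, and fix a lifted chamber $\sU$ over $\cB$. Each element of $\Gamma$ has a unique lift preserving $\sU$, and these lifts define a holomorphic action of $\Gamma$ on $\widetilde\Sigma$.

\begin{prop}\label{criterion}
Let $P\trianglelefteq\Gamma$ be a normal $p$-subgroup, let $s\in\Gamma$, and let $T$ be an autoequivalence preserving $\Sigma$. Suppose that the following hold.
\begin{enumerate}
\item Every $P$-orbit of simples of $\cB$ is preserved by $s$.
\item $T$ has a lift $t$ to $\widetilde\Sigma$ that commutes with $P$.
\item $sT^k\cB\neq T^k\cB$ for all $k\neq0$.
\end{enumerate}
Then $H_*(\Sigma;\bF_p)$ and $H_*(\widetilde\Sigma;\bF_p)$ are infinite dimensional, and $\pi_k(\Sigma)$ is infinitely generated for some $k\geq2$.
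\end{prop}
\begin{proof}
Set $Y=\widetilde\Sigma$. Let $y_0\in\sU$ be the point at which every simple of $\cB$ has central charge $\ii$. It is fixed by $\Gamma$.

The central charge of a point $y\in Y^P$ is constant on $P$-orbits of simples. By (1), $sy$ and $y$ therefore have the same central charge. Since the central charge map is locally injective, the closed set $\{y\in Y^P\mid sy=y\}$ is also open in $Y^P$. Hence $s$ fixes pointwise the connected component $Y_0$ of $Y^P$ through $y_0$.

By (2), $t$ permutes the components of $Y^P$. The point $t^ky_0$ has heart $T^k\cB$, so by (3) it does not lie in $Y_0$ when $k\neq0$. The components $t^kY_0$ are thus pairwise distinct, and $H_*(Y;\bF_p)$ is infinite dimensional by Theorem~\ref{smith}. The same argument applies to $Y=\Sigma$, with $T$ in place of $t$.

Finally, suppose that $\pi_k(\Sigma)$ were finitely generated for all $k\geq2$. By Serre's theorem, the simply connected space $\widetilde\Sigma$ would have finitely generated homology in each degree. Since it is a finite dimensional manifold, this contradicts the above.
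\end{proof}

\section{Chiral Twists on McKay Quivers}\label{sec mckay}

This section verifies the hypotheses of Proposition~\ref{criterion}. So as to treat both parts of Theorem~\ref{main intro} at once, we allow the skew group algebra to be deformed.

\subsection{Setup}
Let $G=V\times A$ be as in Theorem~\ref{main intro}(1), and set $G_0:=V\times\mu_3\subseteq G$. Write the character group $\widehat G$ additively, and let $\chi_i$ be the character of $x_i$, so that $\chi_1+\chi_2+\chi_3=0$. Indices are read modulo $3$. Restriction of characters gives a surjection
\[
\widehat G\to\widehat G_0=\{0,e_1,e_2,e_3\}\times\bZ/3,\qquad \chi_i\mapsto(e_i,1),
\]
where $e_1,e_2,e_3$ are the non-trivial characters of $V$. We say that $u\in\widehat G$ \emph{lies over} its image. The kernel $N$ is a $3$-group. The McKay quiver has vertex set $\widehat G$, and arrows $u\to u+\chi_i$.

The group $\Gamma:=N\rtimes\mathfrak S_3$ acts on this quiver, with $N$ acting by translation and $\mathfrak S_3$ by permuting the $\chi_i$. Set $g=(123)$, $s=(12)$, and
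\[
P:=N\rtimes\langle g\rangle,
\]
which is a normal $3$-subgroup of $\Gamma$.

\begin{dfn}\label{mckay type}
A $\bC$-algebra $\Lambda\supseteq\bC G$ is of \emph{McKay type} if the following hold.
\begin{enumerate}
\item $\Lambda$ has a complete descending filtration $\Lambda=F^0\supseteq F^1\supseteq\cdots$ such that $\gr\Lambda\cong\bC[x_1,x_2,x_3]\#G$ as graded algebras containing $\bC G$. In particular the simple modules $S_u$ are indexed by $u\in\widehat G$.
\item The category $\cD\subset\Db(\fmod\Lambda)$ of complexes with finite length cohomology is $3$-Calabi--Yau.
\item $\Gamma$ acts on $\Lambda$ by automorphisms, in such a way that $\gamma S_u\cong S_{\gamma u}$ for all $\gamma$ and $u$.
\end{enumerate}
\end{dfn}

Fix such an algebra. Write $\cB$ for its finite length modules, $Q_u$ for the projective cover of $S_u$, and $T_u$ for the twist in $S_u$. The last exists by the following.

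\begin{lem}\label{exts}
With notation as above, the following statements hold.
\begin{enumerate}
\item Each $S_u$ is spherical. The space $\Ext^1(S_u,S_v)$ is one-dimensional if there is an arrow $u\to v$, and zero otherwise. Distinct simples not joined by an arrow are orthogonal.
\item If $v=u+\chi_i$ and $w=v+\chi_j$ with $i\neq j$, then $T_uS_v$ is orthogonal to $S_w$.
\end{enumerate}
\end{lem}
\begin{proof}
Since the filtration is complete, for a finite length module $E$ with its radical filtration, a graded projective resolution of $\gr E$ lifts to a projective resolution of $E$ with the same multiplicities.

(1) The Koszul complex lifts to a resolution
\[
0\to Q_u\to\bigoplus_iQ_{u-\chi_i}\to\bigoplus_iQ_{u+\chi_i}\to Q_u\to S_u\to0 .
\]
The seven characters $0,\pm\chi_i$ are distinct, already in $\widehat G_0$. So applying $\Hom(-,S_v)$ kills all differentials, and the claims follow.

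(2) By (1), $E:=T_uS_v$ is the non-split extension with top $S_u$ and socle $S_v$. Hence $\gr E$ is $\bC[x_1,x_2,x_3]/(x_i^2,x_j,x_k)$, generated in weight $u$, where $\{i,j,k\}=\{1,2,3\}$. Its Koszul resolution involves only the projectives at the vertices $u+\xi$, where $\xi$ is the sum of a subset of $\{2\chi_i,\chi_j,\chi_k\}$. The only such sums with second coordinate $2$ lie over $(0,2)$ and $(e_i,2)$, whereas $w-u$ lies over $(e_k,2)$. Thus $Q_w$ does not occur in the lifted resolution, and $\Hom^*(E,S_w)=0$.
\end{proof}

Let $\Sigma=\cStab\cD$, fix a lifted chamber over $\cB$, and write $t_u$ for the resulting lift of $T_u$. By \eqref{equivariance},
\begin{equation}\label{gamma}
\gamma\, t_u\,\gamma^{-1}=t_{\gamma u}\qquad\text{for all }\gamma\in\Gamma .
\end{equation}
In Lemma~\ref{exts}(2) there is also an arrow $w\to u$, and we call $u\to v\to w\to u$ a \emph{triangle}. Combining Lemma~\ref{exts} with Theorem~\ref{relations} gives the following relations.
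\begin{itemize}
\item[(R1)] If $u$ and $v$ are not joined by an arrow, then $t_u$ commutes with $t_v$.
\item[(R2)] If $u\to v\to w\to u$ is a triangle, then $t_w$ commutes with $t_ut_vt_u^{-1}$.
\end{itemize}

\subsection{Positive and Negative Strings}
The chiral orbit consists of the following modules of length three.

\begin{dfn}
A \emph{string of type $i$} is a triple $b=(b_0,b_1,b_2)$ of vertices with $b_k=b_0+k\chi_i$. It is \emph{positive} if $b_0$ lies over $(e_{i+1},0)$, and \emph{negative} if $b_0$ lies over $(e_{i-1},0)$. Set
\[
M_b:=T_{b_0}T_{b_1}S_{b_2},\qquad t_b:=t_{b_0}\bigl(t_{b_1}t_{b_2}t_{b_1}^{-1}\bigr)t_{b_0}^{-1}.
\]
\end{dfn}

Thus $M_b$ is spherical, and $t_b$ lifts the twist in $M_b$. The group $P$ permutes the positive strings, and $s$ exchanges positive and negative strings.

There is no arrow between $b_0$ and $b_2$, since $b_2-b_0$ lies over $(0,2)$. It follows from Lemma~\ref{exts}(1) that $M_b$ is a module, and that there are exact sequences
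\begin{equation}\label{two sequences}
0\to T_{b_1}S_{b_2}\to M_b\to S_{b_0}\to0,\qquad
0\to S_{b_2}\to M_b\to T_{b_0}S_{b_1}\to0 .
\end{equation}
It also follows, from (R1), that
\begin{equation}\label{second form}
t_b=c\,t_{b_2}\,c^{-1},\qquad\text{where } c=t_{b_0}t_{b_1}t_{b_0}^{-1}.
\end{equation}

\begin{prop}\label{strings commute}
If $a\neq b$ are positive strings, then $M_a$ and $M_b$ are orthogonal, and $t_at_b=t_bt_a$.
\end{prop}
\begin{proof}
After applying a power of $g$, and exchanging $a$ and $b$ if necessary, we may assume that $b$ has type $1$ and $a$ has type $1$ or $3$. We claim that for $k=0,1,2$ the simple $S_{a_k}$ is orthogonal to $M_b$, and $t_{a_k}$ commutes with $t_b$. This clearly suffices.

The vertices of a positive string lie over the following characters.
\[
\begin{array}{c|ccc}
&k=0&k=1&k=2\\ \hline
\text{type }1&(e_2,0)&(e_3,1)&(e_2,2)\\
\text{type }3&(e_1,0)&(e_2,1)&(e_1,2)
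\end{array}
\]
In particular $a$ and $b$ have no common vertex. Every arrow raises the second coordinate by one. An arrow from a vertex over $(e_i,k)$ to a vertex over $(e_j,k+1)$ requires $i\neq j$, and is then given by $\chi_l$, where $l$ is the remaining index. If no arrow joins $a_k$ to a vertex of $b$, then the claim for $a_k$ holds by Lemma~\ref{exts}(1) and (R1).

Suppose that $a$ has type $1$. By the table, any arrow between $a$ and $b$ is given by $\chi_1$, and goes from position $0$ to $1$, or from position $1$ to $2$. This would force $a=b$, so there are no such arrows.

Suppose that $a$ has type $3$. By the table, no arrow joins $a_1$ to $b$.

The only possible arrows between $a_0$ and $b$ are $a_0\to b_1$, given by $\chi_2$, and $b_2\to a_0$, given by $\chi_3$. Since $b_2=b_1+\chi_1$, one exists if and only if the other does, and then $b_1\to b_2\to a_0\to b_1$ is a triangle. By Lemma~\ref{exts}, $S_{a_0}$ is orthogonal to both outer terms of the first sequence in \eqref{two sequences}. By (R1) and (R2), $t_{a_0}$ commutes with $t_{b_0}$ and with $t_{b_1}t_{b_2}t_{b_1}^{-1}$, hence with $t_b$.

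The only possible arrows between $a_2$ and $b$ are $b_1\to a_2$, given by $\chi_2$, and $a_2\to b_0$, given by $\chi_3$. Again one exists if and only if the other does, and then $b_0\to b_1\to a_2\to b_0$ is a triangle. The claim follows as before, now using the second sequence in \eqref{two sequences} together with \eqref{second form}.
\end{proof}

Write $T_+$ for the product of the twists in the $M_b$ over all positive strings $b$, and $T_-$ for the corresponding product over all negative strings. Then $sT_+s^{-1}$ agrees with $T_-$ on objects.

\begin{lem}\label{chiral}
$T_+^k\cB\neq T_-^k\cB$ for all $k\neq0$.
\end{lem}
\begin{proof}
Let $\cN$ be the triangulated subcategory generated by the $M_b$ with $b$ negative. Applying $s$ to Proposition~\ref{strings commute} shows that these are pairwise orthogonal spherical modules. Their finite direct sums therefore form a subcategory of $\cB$ closed under kernels, cokernels and extensions. Consequently every cohomology module of an object of $\cN$ is such a direct sum.

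Suppose that $T_+^k\cB=T_-^k\cB$ with $k\neq0$, and choose a positive string $a$. By orthogonality $T_+^kM_a\cong M_a[-2k]$, so $E:=T_-^{-k}M_a$ lies in $\cB[2k]$. By the definition of the twists, there is a morphism between $M_a$ and $E$, in a direction depending on the sign of $k$, whose cone lies in $\cN$. The objects $M_a$ and $E$ are concentrated in degrees that differ by at least two, so $M_a$ is a cohomology module of this cone. Comparing lengths, $M_a\cong M_b$ for some negative string $b$. But a string is determined by the composition factors of its module, and no string is both positive and negative.
\end{proof}

\subsection{Non-Asphericity}
The following is the main result of the paper.

\begin{thm}\label{main}
Suppose that $\Lambda$ is of McKay type. Then both $\cStab\cD$ and its universal cover have infinite dimensional homology with $\bF_3$-coefficients, and $\pi_k(\cStab\cD)$ is infinitely generated for some $k\geq2$.
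\end{thm}
\begin{proof}
We check the three hypotheses of Proposition~\ref{criterion}, with $p=3$ and $T=T_+$.

(1) The $P$-orbits in $\widehat G$ are the preimages of the sets $\{(0,k)\}$ and $\{(e_1,k),(e_2,k),(e_3,k)\}$, for $k\in\bZ/3$. Each is preserved by $s$.

(2) Let $t$ be the product of the $t_b$ over all positive strings. It lifts $T_+$. By \eqref{gamma}, conjugation by an element of $P$ permutes the factors, and by Proposition~\ref{strings commute} the factors commute. Hence $t$ commutes with $P$.

(3) Since $sT_+^k\cB=T_-^k\cB$, this is Lemma~\ref{chiral}.
\end{proof}

\begin{cor}\label{quotient cor}
Theorem~\ref{main intro} holds for $R=\bC[[x_1,x_2,x_3]]^G$.
\end{cor}
\begin{proof}
Since $G\subset\mathrm{SL}_3(\bC)$, the algebra $\Lambda=\bC[[x_1,x_2,x_3]]\#G$ is an NCCR of $R$, and $\cD$ is $3$-Calabi--Yau. Filter $\Lambda$ by order of vanishing. The group $\mathfrak S_3$ acts by permuting the $x_i$ and conjugating $G$. A character in $N$ acts by fixing the $x_i$ and rescaling each element of $G$, which on modules is tensoring by that character. Thus $\Lambda$ is of McKay type, and Theorem~\ref{main} applies.
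\end{proof}

\section{Quotients of Flops}\label{sec flops}

The singularity $\bC^3/G_0$ has three curves of $A_1$ singularities. In this section we deform them away, keeping both the NCCR and its symmetry. Here $G=G_0$, so $N$ is trivial and $\Gamma=\mathfrak S_3$.

\subsection{Deforming the Skew Group Algebra}
Let $h_i\in V$ be the element that fixes $x_i$ and negates the other two coordinates. Let $B$ be the quotient of $\bC[\alpha_1,\alpha_2,\alpha_3]\langle x_1,x_2,x_3\rangle\#V$, in which the $\alpha_i$ are central, by the relations
\begin{equation}\label{B relations}
[x_{i+1},x_{i+2}]=2\alpha_ix_ih_i\qquad(i=1,2,3).
\end{equation}
This is a family of Drinfeld orbifold algebras in the sense of \cite{SW}. It is graded by $\deg x_i=\deg\alpha_i=1$. The relations are preserved by the action of $\mathfrak S_3$ in which $\gamma$ sends
\[
x_i\mapsto\operatorname{sgn}(\gamma)\,x_{\gamma(i)},\qquad h_i\mapsto h_{\gamma(i)},\qquad\alpha_i\mapsto\alpha_{\gamma(i)} .
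\]
Set $\beta_i:=2\alpha_{i+1}\alpha_{i+2}$ and $\alpha:=\alpha_1\alpha_2\alpha_3$, and consider
\[
X_i:=x_i^2-\beta_ih_i,\qquad W:=\tfrac12(x_1x_2x_3+x_3x_2x_1).
\]

\begin{lem}\label{centre}
With notation as above, the following statements hold.
\begin{enumerate}
\item The $X_i$ are central. The algebra $B$ is free over the polynomial ring $C$ generated by the $\alpha_i$ and $X_i$, with basis $x_1^{\epsilon_1}x_2^{\epsilon_2}x_3^{\epsilon_3}h$, where $\epsilon_i\in\{0,1\}$ and $h\in V$.
\item $W$ is central, and $W^2=X_1X_2X_3+\sum_i\alpha_i^2X_i^2-4\alpha^2$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The two sides of \eqref{B relations} have the same $V$-weight. The Jacobi identity holds term by term, since $[x_ih_i,x_i]=0$. By the diamond lemma, the elements $x_1^{n_1}x_2^{n_2}x_3^{n_3}h$ therefore form a basis of $B$ over $\bC[\alpha_1,\alpha_2,\alpha_3]$. Next,
\begin{align*}
[x_1^2,x_2]&=2\alpha_3[x_1,x_3]h_3=-2\beta_1x_2h_1=[\beta_1h_1,x_2],\\
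[x_1^2,x_3]&=-2\alpha_2[x_1,x_2]h_2=-2\beta_1x_3h_1=[\beta_1h_1,x_3].
\end{align*}
Since $X_1$ visibly commutes with $x_1$ and with $V$, it is central, and by symmetry so are $X_2$ and $X_3$. The statement on freeness follows, because $X_i$ has leading term $x_i^2$.

(2) Set $y_i:=\alpha_iX_ih_i$, so that $\alpha_ix_i^2h_i=y_i+2\alpha$. The relations give
\[
[x_1,x_2x_3]=2(y_3-y_2),\qquad [x_2,x_3]x_1=2y_1+4\alpha .
\]
Writing $d:=y_1-y_2+y_3+2\alpha$, it follows that $x_1x_2x_3=W+d$ and $x_3x_2x_1=W-d$. The first displayed identity shows that $W=x_1x_2x_3-d$ is invariant under $g$. Furthermore
\[
[x_1,x_1x_2x_3]=2x_1(y_3-y_2)=[x_1,d],
\]
so $W$ commutes with $x_1$, hence with every $x_i$. It also commutes with $V$, so it is central. Therefore
\[
W^2-d^2=x_1x_2x_3\cdot x_3x_2x_1=(X_1+\beta_1h_1)(X_2-\beta_2h_2)(X_3+\beta_3h_3).
\]
On adding $d^2$ to the right hand side, the coefficients of $h_1,h_2,h_3$ cancel. The remaining terms are $X_1X_2X_3-8\alpha^2$ and $\sum_i\alpha_i^2X_i^2+4\alpha^2$.
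\end{proof}

\subsection{The Isolated Examples}
Fix $m\geq1$, set $r=3m-1$, and define
\[
\widetilde\Lambda:=B\otimes_C\bC[[X_1,X_2,X_3]],\qquad\text{where }\alpha_i\mapsto X_i^{r}.
\]
Since $X_i^r$ has degree $2r\equiv1\bmod 3$, the grading on $B$ induces an action of $\mu_3$ on $\widetilde\Lambda$. The action of $\mathfrak S_3$ also descends, and commutes with that of $\mu_3$. Set
\[
\Lambda:=\widetilde\Lambda\#\mu_3,\qquad \widetilde R:=\bC[[X_1,X_2,X_3]][W]\subset\widetilde\Lambda,\qquad R:=\widetilde R^{\mu_3}.
\]

\begin{prop}\label{is NCCR}
With notation as above, the following statements hold.
\begin{enumerate}
\item There is a $\mu_3$-equivariant isomorphism $\widetilde R\cong\widetilde R_m$. This is an isolated $cD_4$ singularity, and $R$ is an isolated Gorenstein singularity.
\item $\Lambda$ is an NCCR of $R$, and $\widetilde\Lambda$ is an NCCR of $\widetilde R$.
\item $\Lambda$ is of McKay type.
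\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{centre}(1), the elements $X^nx^\epsilon h$ form a topological basis of $\widetilde\Lambda$. Give such an element order $2|n|+|\epsilon|$. The substitution $\alpha_i\mapsto X_i^r$ strictly raises degree, and $B/(\alpha_1,\alpha_2,\alpha_3)=\bC[x_1,x_2,x_3]\#V$. Hence order defines complete algebra filtrations, with
\begin{equation}\label{gr}
\gr\widetilde\Lambda=\bC[x_1,x_2,x_3]\#V,\qquad\gr\Lambda=\bC[x_1,x_2,x_3]\#G_0 .
\end{equation}
The initial terms of $X_i$ and $W$ are $x_i^2$ and $x_1x_2x_3$. By Lemma~\ref{centre}(2), $\widetilde R$ is therefore free over $\bC[[X_1,X_2,X_3]]$ with basis $1,W$. It follows that $\gr\widetilde R=\bC[x_1,x_2,x_3]^V$ and $\gr R=\bC[x_1,x_2,x_3]^{G_0}$.

(1) By Lemma~\ref{centre}(2), $\widetilde R$ is the hypersurface
\[
W^2=\eta\,X_1X_2X_3+\sum_iX_i^{6m},\qquad\text{where }\eta=1-4(X_1X_2X_3)^{2r-1}.
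\]
Choose a $\mu_3$-invariant unit $\lambda$ with $\lambda^{6m-3}=\eta$. The coordinates $X_i/\lambda$ and $W/\lambda^{3m}$ then satisfy the equation of $\widetilde R_m$. At a singular point of the latter, $W=0$ and $X_1X_2X_3=-6mX_i^{6m}$ for all $i$. Substituting into the equation forces all $X_i$ to vanish, so the singularity is isolated. On a general hyperplane the cubic term has three distinct factors, so it is $cD_4$. Finally, $\mu_3$ acts freely away from the origin and preserves the form $dX_1\,dX_2\,dX_3/W$. Hence $R$ is isolated and Gorenstein.

(2) We treat $\Lambda$, the other case being identical. The ring $R$ is central in $\Lambda$. Since $\Lambda$ is finite free over $\bC[[X_1,X_2,X_3]]$, it is a maximal Cohen--Macaulay $R$-module. By \eqref{gr} it has finite global dimension. It remains to write $\Lambda$ as the endomorphism ring of a reflexive module, which we do by passing to associated graded objects as in \cite{EG}.

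Let $e\in\bC G_0$ be the idempotent of the trivial character, and set $M:=\Lambda e$. This is a reflexive $R$-module, and $\gr M=\bC[x_1,x_2,x_3]$. Say that $\varphi\in\End_R(M)$ has order at least $k$ if $\varphi(F^jM)\subseteq F^{j+k}M$ for all $j$. This filtration is separated, and it is exhaustive because $\gr M$ is finitely generated over $\gr R$. Consider
\[
\gr\Lambda\to\gr\End_R(M)\hookrightarrow\End_{\gr R}(\gr M).
\]
Since $G_0$ contains no reflections, the composition is bijective by Auslander's theorem \cite{A}. Hence so is the first map, and by completeness $\Lambda\cong\End_R(M)$.

(3) The first condition in Definition~\ref{mckay type} is \eqref{gr}. The second holds for any NCCR of a complete local Gorenstein ring of dimension three \cite{IR}. For the third, $\mathfrak S_3$ acts on $\Lambda$ by permuting the $h_i$ and fixing $\mu_3$, so it permutes the simples as required.
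\end{proof}

Combining Proposition~\ref{is NCCR} with Theorem~\ref{main} gives the following.

\begin{cor}\label{isolated cor}
Theorem~\ref{main intro} holds for $R=\widetilde R_m^{\,\mu_3}$.
\end{cor}

Since $\widetilde R_m$ is terminal and has an NCCR, it is the base of a flopping contraction from a smooth $3$-fold \cite{VdB}. The category in Corollary~\ref{isolated cor} is thus the $\mu_3$-equivariant version of the affine category attached to that flop in \cite{HW}.

\section{Coverings and Birational Geometry}

\subsection{No Aspherical Base}
For a flop, the stringy K\"ahler moduli space is obtained by removing the $\bC$-action and then dividing by autoequivalences \cite{HW}. For our singularities, no quotient of this kind is a $K(\pi,1)$.

\begin{cor}\label{no cover}
For $R$ as in Theorem~\ref{main intro}, neither $\cStab\cD$ nor $\cStab\cD/\bC$ is a covering space of an aspherical space or orbifold.
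\end{cor}
\begin{proof}
Fix a non-zero object. Its largest phase and the logarithm of its mass are continuous functions on $\cStab\cD$ \cite{B2}, and $\bC$ acts simply transitively on the pairs of values they can take. Hence $\cStab\cD$ is homeomorphic to $\bC\times(\cStab\cD/\bC)$. By Theorem~\ref{main}, neither space has contractible universal cover.
\end{proof}

\subsection{Non-Projective Flops}
We finish with the geometry behind the strings. None of the proofs above depend on it.

\begin{rem}\label{geometry}
Take $G=G_0$. The McKay correspondence for $\mu_3$ identifies $\cD$ with the $V$-equivariant category of local $\bP^2$. A string module of type $i$ becomes the skyscraper sheaf at the $i$th coordinate point, twisted by a character of $V$. Resolving the quotient by $V$ gives the toric $3$-fold $X$ with the following triangulation.
\[
\begin{tikzpicture}[scale=1.05]
\coordinate (O) at (0,0);
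\coordinate (V1) at (90:2);\coordinate (V2) at (210:2);\coordinate (V3) at (330:2);
\coordinate (P1) at (90:1);\coordinate (P2) at (210:1);\coordinate (P3) at (330:1);
\coordinate (M1) at (270:1);\coordinate (M2) at (30:1);\coordinate (M3) at (150:1);
\draw (V1)--(V2)--(V3)--cycle;
\draw (P1)--(P2)--(P3)--cycle;
\draw (O)--(V1) (O)--(V2) (O)--(V3);
\draw[ultra thick] (P1)--(M3) (P2)--(M1) (P3)--(M2);
\draw[thick,densely dashed] (P1)--(M2) (P2)--(M3) (P3)--(M1);
\foreach \p in {O,V1,V2,V3,P1,P2,P3,M1,M2,M3}{\fill (\p) circle (1.6pt);}
\end{tikzpicture}
\]
The strings of one sign correspond to the three disjoint $(-1,-1)$-curves drawn in bold, and those of the other sign to the dashed curves. The two triples have the same total class. For this reason, flopping all three bold curves produces a numerically trivial effective curve class, and so a crepant resolution that is not projective. It is a variant of the classical non-regular triangulation of two nested triangles. By contrast, the three twists commute even on the universal cover, since commutativity only involves two curves at a time.

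This suggests a question that we leave open. Is $\cStab\cD$ contractible precisely when every crepant resolution of $\Spec R$ is projective?
\end{rem}

\end{document}
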